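\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}

\begin{document}

\begin{abstract}
Khodorovskiy conjectured, and Evans and Smith proved, that a symplectic $4$-manifold with $[\omega]=K$ and $b_2^+>1$ contains only finitely many of the rational homology balls $B_{p,q}$. We treat the opposite problem, that of existence. We show that $B_{p,q}$ embeds symplectically in a smooth surface of sufficiently large degree $k$ in $\C P^3$ if and only if $p$ is prime to $k-4$. This is a case of a general theorem: a Weinstein domain, of any dimension and any size, embeds in the Donaldson hypersurfaces of large degree in a closed symplectic manifold exactly when the evident homotopy condition holds. As applications, we determine which closed manifolds occur as Lagrangians in projective hypersurfaces of large degree, and which Weinstein domains embed in Fermat Milnor fibers.
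\end{abstract}

\title[Rational Homology Balls in Hypersurfaces]{Embeddings of Rational Homology Balls and Weinstein Domains in Hypersurfaces of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The rational blow-down, introduced by Fintushel and Stern \cite{FS} in 1997, removes a linear plumbing of spheres from a $4$-manifold and fills the resulting lens space with a rational homology ball. The relevant balls form a family $B_{p,q}$, indexed by coprime integers $p>q\geq1$, with $\partial B_{p,q}=L(p^2,pq-1)$. Those used by Fintushel and Stern are $B_n=B_{n,1}$. The number $\ell$ of spheres in the plumbing is called the \textit{length}, and for $B_n$ it is $n-1$.

Symington \cite{Sy} made the operation symplectic. Khodorovskiy \cite{Kh2} constructed its inverse, whose input is a symplectically embedded ball, and in \cite{Kh1} she took up the resulting problem: \textbf{which of these balls embed symplectically in a given $4$-manifold?} She conjectured that a manifold modeled on a surface of general type contains $B_n$ for only finitely many $n$, and proved a partial result. The conjecture was settled by Evans and Smith.

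\begin{thm}\label{thm:ES}
\cite{ES} Let $(X,\omega)$ be a closed symplectic $4$-manifold with $b_2^+(X)>1$ whose canonical class is $K=[\omega]$. If $B_{p,q}$ embeds symplectically in $X$, then $\ell\leq4K^2+7$.
\end{thm}

Algebraic counterparts are proved in \cite{RU,FRU}. All of these are non-existence results, and they leave open whether a large $K^2$ is ever \textit{sufficient}. The basic test case is a smooth surface of degree $k\geq5$ in $\C P^3$, where $K$ is $k-4$ times the hyperplane class. Kronheimer asked which $B_n$ embed in the quintic, and Theorem~\ref{thm:ES} was applied in \cite{ES} to the symplectic form of his question. The usual source of embeddings is an explicit degeneration to a surface with a Wahl singularity, as in \cite{Ra}, and this produces particular balls in particular degrees. Our first result answers the symplectic question for each ball in all large degrees.

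\begin{thm}\label{thm:balls}
For each $B_{p,q}$ there is a $k_0$ with the following property. If $X\subset\C P^3$ is a smooth surface of degree $k\geq k_0$, with the Fubini--Study form, then $B_{p,q}$ embeds symplectically in $X$ if and only if $\gcd(p,k-4)=1$.
\end{thm}

\noindent Here $B_{p,q}$ may have any prescribed size, on which $k_0$ then depends. Thus, apart from the divisibility of $K$, every obstruction to embedding a given ball disappears in high degree.

The same holds for arbitrary Weinstein domains, in all dimensions. Let $(M,\omega)$ be a closed symplectic manifold of dimension $2m+2\geq4$, and let $L$ be a complex line bundle with $c_1(L)=[\omega]$. Donaldson \cite{Do} constructed symplectic hypersurfaces $X_k\subset M$ dual to $c_1(L^k)$, for all large $k$. When $M$ is projective, $L$ is ample and $\omega$ is K\"ahler, one may take $X_k$ to be any smooth member of $|L^k|$ (see section~\ref{sec:AH}).

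\begin{defn}\label{d:formal}
Let $(W,\lambda)$ be a Weinstein domain of dimension $2m$. A \textit{formal embedding of degree $k$} is a continuous map $f:W\to M$ such that:
\begin{itemize}
\item $f^*[\omega]=0$ in $H^2(W;\R)$, and
\item $f^*TM\cong TW\oplus f^*L^k$ as complex vector bundles.
\end{itemize}
\end{defn}

\noindent A symplectic embedding $W\hookrightarrow X_k$ gives a formal one, since $X_k$ has normal bundle $L^k$. Our main theorem is the converse.

\begin{thm}\label{thm:main}
For every Weinstein domain $(W,\lambda)$ of dimension $2m$ there is a $k_0$ such that, for $k\geq k_0$, the following are equivalent:
\begin{itemize}
\item $(W,d\lambda)$ embeds symplectically in $(X_k,\omega)$;
\item $W$ admits a formal embedding of degree $k$.
\end{itemize}
\end{thm}

\noindent No rescaling of $\lambda$ is involved, $W$ need not be flexible, and real dimension four is included. The theorem is deduced from a relative form of Donaldson's theorem (Theorem~\ref{thm:ext}): a Weinstein hypersurface in $M$ with normal bundle $L^k$ extends, for large $k$, to a closed symplectic hypersurface isotopic to $X_k$.

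In the setting of \cite{Kh1}, where the symplectic class is the canonical class, the criterion becomes numerical.

\begin{thm}\label{thm:canonical}
Let $M$ be a simply connected smooth projective threefold, $L$ an ample line bundle, and $W$ a $4$-dimensional Weinstein domain. There is a $k_0$ with the following property. Let $X\in|L^k|$ be smooth, $k\geq k_0$, with a K\"ahler form in the class $K_X$, and let $r$ be the divisibility of $K_X$ in $H^2(X;\Z)$. Then $W$ embeds symplectically in $X$ if and only if $c_1(W)$ is torsion and divisible by $r$. In particular, $B_{p,q}$ embeds if and only if $\gcd(p,r)=1$.
\end{thm}

There are two further consequences. First, we obtain a $K$-theoretic criterion for a closed manifold to be a Lagrangian in projective hypersurfaces of large degree (Corollary~\ref{cor:lag}). It is satisfied by every orientable $3$-manifold and every exotic sphere. Second, a Weinstein domain embeds exactly in some Fermat Milnor fiber if and only if its tangent bundle is trivial (Theorem~\ref{thm:milnor}).

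Our $k_0$ is not explicit, so we obtain nothing new about the quintic itself. By Theorem~\ref{thm:ES}, the $k_0$ of Theorem~\ref{thm:balls} must grow at least like $\ell^{1/3}$. We also make no claim that our balls come from algebraic degenerations.

The closest earlier result that we know is due to Gayet \cite{Ga}. He showed that a compact real hypersurface of $\R^{m+1}$ occurs, many times over, as a Lagrangian in every smooth hypersurface of large degree in $\C P^{m+1}$. That construction takes place in a small ball of the ambient space. It cannot produce $B_{p,q}$, on which the hyperplane class must have order $p$. Sections of $L^k$ concentrated along a given set were used by Auroux, Gayet and Mohsen \cite{AGM} and by Giroux \cite{Gi} to make a Donaldson hypersurface \textit{avoid} that set. We use such sections to make it contain the set. The other tools are Gromov's $h$-principle and twisting construction \cite{Gr,EM}, the Stein existence theorem \cite{CE}, Auroux's parametric transversality theorem \cite{Au}, and the correction of approximately holomorphic sections to holomorphic ones, as in \cite{Do,GP}.

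Section~\ref{sec:background} collects what we need about the balls $B_{p,q}$, Weinstein domains and asymptotically holomorphic sections. The proof of Theorem~\ref{thm:main} occupies section~\ref{sec:proof} and has four steps. In \textit{Step 1} we realize a formal embedding by a symplectic hypersurface $W\subset M$. In \textit{Step 2} we give $W$ a Stein neighborhood. In \textit{Step 3} we construct a section of $L^k$ which vanishes on $W$, is exponentially large around $W$, and is exponentially small farther out. In \textit{Step 4} we add it to a Donaldson section and show that the isotopy class of the zero set does not change. Section~\ref{sec:appl} contains the applications.

\section{Background}\label{sec:background}

We normalize $d^c$ so that $dd^c=\frac{i}{2\pi}\partial\db$. The trivial bundle with metric $|1|^2=e^{-\rho}$ then has Chern form $dd^c\rho$. A \textit{hypersurface} has real codimension two.

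\subsection{The rational homology balls $B_{p,q}$}\label{sec:bpq}
The group $\mu_p$ acts freely on the simply connected affine surface $\{xy=z^p+1\}$ by
\[
\zeta\cdot(x,y,z)=(\zeta x,\zeta^{-1}y,\zeta^qz).
\]
The quotient is the Milnor fiber of the Wahl singularity $\frac1{p^2}(1,pq-1)$; see \cite{LM,Ev}. By $B_{p,q}$ we mean any Weinstein domain with this completion. It has $H_1\cong H^2\cong\Z/p$. The nowhere vanishing form $dx\wedge dz/x$ transforms by the faithful character $\zeta^q$. Hence
\begin{equation}\label{eq:c1}
c_1(B_{p,q})\ \text{ generates }\ H^2(B_{p,q};\Z)\cong\Z/p .
\end{equation}

\subsection{Weinstein and Stein domains}\label{sec:weinstein}
Our reference is \cite{CE}. A \textit{Weinstein domain} is a compact manifold $W^{2m}$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic, and the Liouville field points outward and is gradient-like for a Morse function constant on $\partial W$. We do not require $W$ to be connected.

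Write $\phi^t$ for the Liouville flow. The \textit{skeleton} $\bigcap_{t\geq0}\phi^{-t}(W)$ is compact, and is a finite union of submanifolds of dimension at most $m$. The domain $W$ has the homotopy type of a finite complex of dimension at most $m$. The \textit{completion} is $\widehat W=W\cup([0,\infty)\times\partial W)$, and we put $W_T=\phi^T(W)\subset\widehat W$.

A \textit{Stein domain} $(V,\varphi)$ is a compact complex manifold with boundary, together with a strictly plurisubharmonic function having $\partial V$ as its regular maximal level. Its Liouville form is $d^c\varphi$.

\begin{thm}\label{thm:CE}
\cite[Theorem 13.5 and Proposition 11.8]{CE} Every Weinstein domain is Weinstein homotopic to a Stein domain. Homotopic Liouville domains have exact symplectomorphic completions.
\end{thm}

Multiplying $\varphi$ by a large constant, we deduce that for every $W$ there are a Stein domain $(V,\varphi)$ and a number $T$ with symplectic inclusions
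\begin{equation}\label{eq:sandwich}
(W,d\lambda)\subset(\operatorname{int}V,dd^c\varphi),\qquad (V,dd^c\varphi)\subset(W_T,d\lambda),
\end{equation}
whose composite is the inclusion $W\subset W_T$.

We also use the $h$-principle for isosymplectic immersions.

\begin{thm}\label{thm:gromov}
\cite[\S3.4.2]{Gr}, \cite[\S16.4]{EM} Let $(W,\omega_W)$ and $(M,\omega)$ be symplectic manifolds with $\dim W<\dim M$. Let $f:W\to M$ satisfy $f^*[\omega]=[\omega_W]$, and suppose that there is a symplectic bundle monomorphism $TW\to f^*TM$. Then $f$ is homotopic to an immersion $g$ with $g^*\omega=\omega_W$.
\end{thm}

\subsection{Review of asymptotically holomorphic sections}\label{sec:AH}
Give $L$ a Hermitian connection with Chern form $\omega$. Let $J$ be a compatible almost-complex structure on $M$, and use the associated metric. For a section $s$ of $L^k$, define the function
\[
\|s\|=|s|+k^{-1/2}|\nabla s| .
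\]
Throughout, $C$ denotes a constant independent of $k$.

\begin{defn}
A sequence of sections $s_k$ of $L^k$ is \textit{asymptotically $J$-holomorphic} if
\[
\|s_k\|+k^{-1}|\nabla\nabla s_k|+|\db s_k|+k^{-1/2}|\nabla\db s_k|\leq C .
\]
It is \textit{transverse} on $A\subset M$ if there is an $\eta>0$ with $\|s_k\|\geq\eta$ on $A$ for all large $k$. If it is asymptotically holomorphic and transverse on $M$, its zero sets $X_k$ are called \textit{Donaldson hypersurfaces}.
\end{defn}

\begin{thm}\label{thm:auroux}
\cite[Theorem 2]{Au} Let $J_t$, $t\in[0,1]$, be a path of compatible almost-complex structures. Let $s_{t,k}$ be asymptotically $J_t$-holomorphic, uniformly in $t$, and continuous in $t$ together with their derivatives. For every $\epsilon>0$ there is, for large $k$, another such family $\sigma_{t,k}$ which is transverse on $M$, uniformly in $t$, and satisfies $\|\sigma_{t,k}-s_{t,k}\|<\epsilon$.
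\end{thm}

Taking $s_{t,k}=0$ gives the existence of Donaldson hypersurfaces. The following relation between sequences of hypersurfaces will be convenient.

\begin{defn}\label{d:sim}
We write $X_k\sim Y_k$ if, for large $k$, the two are joined by an isotopy of closed hypersurfaces that is \textit{nearly complex}. This means that every tangent space of every member lies within $\epsilon_k$ of a $J$-complex hyperplane, where $\epsilon_k\to0$ and $J$ ranges over a fixed compact set of compatible structures.
\end{defn}

For large $k$, all members of such an isotopy are symplectic. They are also symplectic for any closed forms $\omega_k$ converging to $\omega$. By Moser's theorem, $(X_k,\omega_k)$ and $(Y_k,\omega_k)$ are then symplectomorphic.

\begin{rmk}\label{r:stable}
If $s_k$ is transverse on $A$ and $|\db s_k|=o(k^{1/2})$, then its zero set is smooth and nearly complex along $A$. Both hypotheses survive the addition of sections $e_k$ with $\sup_A\|e_k\|\to0$.
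\end{rmk}

The next lemma is a relative version of the argument for Auroux's uniqueness theorem.

\begin{lemma}\label{l:changeJ}
Let $X_k$ be Donaldson hypersurfaces for $J_0$, and let $J_1$ be another compatible structure. Then there are Donaldson hypersurfaces $X_k'$ for $J_1$ with $X_k\sim X_k'$. If $J_0=J_1$ near a closed set $P$, the isotopy can be taken stationary near $P$.
\end{lemma}

\begin{proof}
Let $s_k$ define $X_k$. Choose a cutoff function $\chi$ equal to $1$ near $P$ and supported where $J_0=J_1$; if $P$ is empty, take $\chi=0$. First deform $s_k$ linearly to $\chi s_k$, keeping $J_0$ fixed. Then keep $\chi s_k$ fixed and deform $J_0$ to $J_1$, without changing it on the support of $\chi$. This gives a family $s_{t,k}$ to which Theorem~\ref{thm:auroux} applies. Let $\sigma_{t,k}$ be the perturbed family.

Choose $\chi'$ equal to $1$ near $P$ and supported in $\{\chi=1\}$, and put
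\[
\sigma'_{t,k}=\sigma_{t,k}+\chi'(s_k-\sigma_{t,k}).
\]
This family is asymptotically holomorphic and equals $s_k$ near $P$. On the support of $\chi'$ it lies within $C\epsilon$ of $s_k$, and elsewhere it equals $\sigma_{t,k}$. So it is transverse if $\epsilon$ is small. The line segment from $s_k$ to $\sigma'_{0,k}$ is transverse as well. After smoothing in $t$, the zero sets form the required isotopy.
\end{proof}

Where $J$ is integrable, the connection makes $L$ holomorphic, and we can correct $s_k$ to a holomorphic section. This needs a pointwise form of H\"ormander's estimate. We prove it by the weight-twisting method of Berndtsson and Charpentier \cite{BC}.

\begin{lemma}\label{l:dbar}
Let $\Omega\subset M$ be open, with $J$ integrable near $\overline\Omega$. Suppose that $\Omega$ is Stein or that $\Omega=M$. If $s_k$ is asymptotically $J$-holomorphic, then for large $k$ there are sections $u_k$ over $\Omega$ with $\db u_k=\db s_k$, such that $\|u_k\|\leq Ck^{-1/2}$ on each fixed compact subset of $\Omega$.
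\end{lemma}

\begin{proof}
Let $u$ be the solution of $\db u=\db s_k$ on $\Omega$ with least $L^2$ norm. Embed $M$ in a Euclidean space. For $x\in\Omega$, put
\[
\psi(y)=-\epsilon\sqrt{1+k|y-x|^2}.
\]
Then $|d\psi|\leq C\epsilon k^{1/2}$ and $|dd^c\psi|\leq C\epsilon k$. If $\epsilon$ is small and $k$ is large, the bundle $L^k\otimes K_\Omega^{-1}$, with its metric multiplied by $e^{-\psi}$, has Chern form at least $k\omega/2$.

The section $ue^\psi$ is orthogonal to the holomorphic $L^2$ sections for the weight $e^{-\psi}$. It is therefore the least solution, for that weight, of its own $\db$-equation. H\"ormander's estimate \cite[Chapter VIII, \S6]{De} gives
\[
\int_\Omega|u|^2e^\psi\leq\frac Ck\int_\Omega|\db s_k+u\,\db\psi|^2e^\psi
\leq\frac Ck\int_\Omega e^\psi+C\epsilon^2\int_\Omega|u|^2e^\psi ,
\]
with $C$ independent of $\epsilon$ and $x$. Fix $\epsilon$ so small that the last term can be absorbed. Since $\int e^\psi=O(k^{-m-1})$, the mean square of $u$ over the ball of radius $k^{-1/2}$ about $x$ is $O(k^{-1})$.

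Rescale this ball to unit size. The rescaled metric and connection are bounded with all derivatives, uniformly for $x$ in a compact set, and $\db u=\db s_k$ has $C^1$ norm $O(k^{-1/2})$. The interior elliptic estimate now gives $\|u\|(x)\leq Ck^{-1/2}$.
\end{proof}

Suppose that $M$ is projective, $L$ is ample and $\omega$ is K\"ahler. Taking $\Omega=M$, we obtain transverse holomorphic sections $s_k-u_k$. They are bounded, so elliptic estimates show that they are asymptotically holomorphic. The smooth members of $|L^k|$ form a connected family of complex hypersurfaces. Hence any choice of them is related by $\sim$ to Donaldson hypersurfaces, as observed in \cite{Do}.

\section{Proof of Main Theorem}\label{sec:proof}

A \textit{Weinstein hypersurface} in $M$ is a Weinstein domain $W\subset M$ of codimension two with $\omega|_W=d\lambda$. Theorem~\ref{thm:main} rests on the following extension theorem.

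\begin{thm}\label{thm:ext}
Let $X_k\subset M$ be Donaldson hypersurfaces, and let $W\subset M$ be a Weinstein hypersurface. Let $I$ be the set of $k$ for which the normal bundle of $W$ is isomorphic to $L^k|_W$. Then for large $k\in I$ there are closed hypersurfaces $Y_k$ such that:
\begin{itemize}
\item $W\subset Y_k$, and
\item $Y_k\sim X_k$.
\end{itemize}
If $P\subset M$ is closed and disjoint from $W$, the isotopy can be taken stationary near $P$.
\end{thm}

\noindent The class $c_1(L)|_W$ is torsion, because $\omega|_W$ is exact. So $I$ is empty or an arithmetic progression.

\textit{\textbf{Step 1}} produces Weinstein hypersurfaces from formal embeddings. \textit{\textbf{Steps 2--4}} prove Theorem~\ref{thm:ext}. We combine the two at the end of the section.

\subsection{Step 1}\label{sec:step1}
In this step $M$ need not be closed. We begin with Gromov's twisting construction (compare \cite[\S12.1]{EM}), in the form that we need.

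\begin{lemma}\label{l:twist}
Let $W$ be a compact manifold with boundary, and let $g:W\to M$ be an embedding of codimension two. Let $\beta_t$, $t\in[0,1]$, be a smooth path of $1$-forms on $W$ such that $\beta_0=0$ and every $g^*\omega+d\beta_t$ is symplectic. Then $g$ is isotopic to an embedding $g'$ with
\[
g'^*\omega=g^*\omega+d\beta_1 .
\]
If all $\beta_t$ vanish on a fixed neighborhood of a closed set $A$, we may take $g'=g$ near $A$. If $\omega=d\Lambda$, we may arrange that $g'^*\Lambda-g^*\Lambda-\beta_1$ is exact.
\end{lemma}

\begin{proof}
Cover the supports of the $\beta_t$ by finitely many coordinate balls or half-balls disjoint from $A$, and subdivide $[0,1]$ finely. By a partition of unity, each increment of $\beta_t$ is a sum of a bounded number of terms $a\,db$. Here $a$ and $b$ are supported in one chart, $b$ is a fixed cutoff of a coordinate function, and $a$ is $C^1$-small. Thus the forms stay symplectic when these terms are added one at a time. It suffices to add one term $a\,db$ supported in a chart $U$.

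Shrinking $U$ slightly, the symplectic neighborhood theorem gives a symplectic embedding
\[
\iota:(U,g^*\omega)\times D_\delta\to M,\qquad\iota(x,0)=g(x),
\]
where $D_\delta\subset\R^2$ is a small disk. For $\delta$ small, the part of its image lying over the supports of $a$ and $b$ misses $g(W\setminus U)$.

Any disk $D_R$ admits an area-preserving \textit{immersion} $\Phi:D_R\to D_\delta$ with $\Phi(0)=0$: squeeze it into a long thin strip, wrap the strip around a small annulus, and translate. Take $R$ so large that $(a,b)$ has values in $D_R$, and set
\[
g'(x)=\iota\bigl(x,\Phi(a(x),b(x))\bigr)\quad\text{on }U,\qquad g'=g\quad\text{elsewhere}.
\]
Being a graph, $g'$ is an embedding isotopic to $g$. It satisfies $g'^*\omega=g^*\omega+da\wedge db$. If $\omega=d\Lambda$, then $g'^*\Lambda-g^*\Lambda-a\,db$ is closed and supported in $U$. It is exact, because every loop in $W$ can be pushed off $U$.
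\end{proof}

\begin{prop}\label{p:realize}
A formal embedding $f:W\to M$ of degree $k$ is homotopic to the inclusion of a Weinstein hypersurface $(W,\lambda)$ with normal bundle $f^*L^k$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:gromov}, $f$ is homotopic to an immersion $g_0$ with $g_0^*\omega=d\lambda$. The skeleton is a finite union of manifolds of dimension at most $m$, and $2m<\dim M$. So a generic $C^1$-small smooth perturbation $g_1$ of $g_0$ is injective on the skeleton. Being an immersion, it embeds a neighborhood of the skeleton. Hence $g_2=g_1\circ\phi^{-T}$ is an embedding of $W$ for large $T$.

The form $g_1^*\omega$ is exact and close to $d\lambda$. We join $g_2^*\omega$ to $g_1^*\omega$ through the forms $(\phi^{-t})^*g_1^*\omega$, and then to $d\lambda$ linearly. This is a path of exact symplectic forms with a continuous family of primitives. Lemma~\ref{l:twist}, applied to each of the two pieces, gives an embedding $g$ homotopic to $f$ with $g^*\omega=d\lambda$.

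The normal line bundle of $g$ has first Chern class
\[
g^*c_1(M)-c_1(W)=c_1(f^*L^k),
\]
so it is isomorphic to $f^*L^k$.
\end{proof}

\subsection{Step 2}\label{sec:step2}
Now let $W$, $I$ and $P$ be as in Theorem~\ref{thm:ext}, with $I$ nonempty. This step takes place in $M\setminus P$. We first enlarge $W$ until it contains a Stein domain.

Extend $W$ by a small collar in $M$. Extending $\lambda$ as a primitive of $\omega$ and using its Liouville flow, we identify the enlarged hypersurface with $W_\epsilon$. Let $\sigma_t:W_\epsilon\to\widehat W$ be a path of embeddings, equal to the identity near $W$, which starts at the inclusion and stretches the outer half of the collar until $\sigma_1(W_\epsilon)=W_T$. Apply Lemma~\ref{l:twist} with $\beta_t=\sigma_t^*\lambda-\lambda$. It shows that the inclusion of $W$ extends to a symplectic embedding of $W_T$.

By \eqref{eq:sandwich}, we obtain a Stein domain $(V,\varphi)$ in $M$ with
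\[
W\subset\operatorname{int}V,\qquad\omega|_V=dd^c\varphi .
\]
Shrinking $V$ slightly, we may assume that these data extend beyond $\partial V$. Since $W_T$ retracts onto $W$, the normal bundle $\nu$ of $V$ is topologically isomorphic to $L^k|_V$ for all $k\in I$, and $c_1(\nu)$ is torsion. Give $\nu$ a flat unitary connection.

Let $N$ be the total space of $\nu$ over $\operatorname{int}V$. It is a complex manifold, and the pullback of $\nu$ has a tautological holomorphic section $w$, whose zero set is $\operatorname{int}V$. For $\delta>0$, consider the strictly plurisubharmonic function
\[
\rho=\varphi+\delta\log(1+|w|^2).
\]

\begin{lemma}\label{l:nbhd}
For small $\delta$, the inclusion of $\operatorname{int}V$ extends to a symplectic embedding $(N,dd^c\rho)\hookrightarrow(M\setminus P,\omega)$.
\end{lemma}

\begin{proof}
The map $w\mapsto w\sqrt{\delta/(1+|w|^2)}$ is a $U(1)$-equivariant symplectomorphism from $(\C,\delta\,dd^c\log(1+|w|^2))$ onto the disk $\{|w|^2<\delta\}$ with the form $dd^c|w|^2$. Since $\nu$ is flat, it identifies $(N,dd^c\rho)$ with the disk bundle $\{|w|^2<\delta\}$ carrying the form $dd^c(\varphi+|w|^2)$. For small $\delta$ this embeds, by the symplectic neighborhood theorem.
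\end{proof}

The point of the logarithm is that $\rho$ tends to infinity along the fibers, although they have small area. This is what allows $W$ to have arbitrary size. Choose numbers
\[
\max_W\varphi<c_0<c_1<\dots<c_5<\max_V\varphi,
\]
and put $\Omega_j=\{\rho<c_j\}$. These are relatively compact Stein open subsets of $N$, which we regard as subsets of $M$, and
\[
W\subset\Omega_0\Subset\Omega_1\Subset\dots\Subset\Omega_5 .
\]
Choose a compatible almost-complex structure $J$ on $M$ which agrees with the complex structure of $N$ near $\overline{\Omega}_5$. Near $P$, let it agree with the structure used to define $X_k$.

\subsection{Step 3}\label{sec:step3}
Here we compare $\nu$ with $L^k$ holomorphically, with control as $k$ grows. Over $N$, the bundle $L$ has Chern form $dd^c\rho$. Hence
\[
L|_N=\mathcal F\otimes(\mathcal O,e^{-\rho}),
\]
where $\mathcal F$ is a flat unitary line bundle.

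\begin{lemma}\label{l:G}
For $k\in I$ there are holomorphic isomorphisms $G_k:\nu\to L^k$ over $\Omega_5$ such that, on $\Omega_4$,
\[
C^{-1}e^{k(c_1-\rho)/2}\leq|G_k|\leq Ce^{k(c_1-\rho)/2},\qquad|\nabla G_k|\leq Ck\,|G_k| .
\]
\end{lemma}

\begin{proof}
The flat bundle $\nu^{-1}\otimes\mathcal F^k$ is topologically trivial. So it is the trivial bundle with a connection $d+i\theta_k$, where $\theta_k$ is a closed real $1$-form. Fix closed forms $\alpha_1,\dots,\alpha_b$ representing a basis of $H^1(N;2\pi\Z)$. After a gauge transformation,
\[
\theta_k=\sum_jx_{j,k}\alpha_j,\qquad0\leq x_{j,k}\leq1 .
\]
On the Stein manifold $\Omega_5$, solve $\db v_j=\alpha_j^{0,1}$ once and for all. Then
\[
\gamma_k=\exp\Bigl(-i\sum_jx_{j,k}v_j\Bigr)
\]
is a holomorphic isomorphism $\nu\to\mathcal F^k$. On $\Omega_4$, the quantities $|\gamma_k|^{\pm1}$ and $|\nabla\gamma_k|$ are bounded independently of $k$. Take $G_k=e^{kc_1/2}\gamma_k\otimes1$.
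\end{proof}

Fix a cutoff function $\chi$ equal to $1$ on $\Omega_3$ and supported in $\Omega_4$, and define a section of $L^k$ over $M$ by
\[
t_k=\chi\,G_k\,w .
\]
It is holomorphic on $\Omega_3$. Since $w$ is fixed, Lemma~\ref{l:G} gives
\begin{equation}\label{eq:small}
\|t_k\|\leq Ck^{1/2}e^{-k(c_2-c_1)/2}\quad\text{on }M\setminus\Omega_2,
\end{equation}
while
\begin{equation}\label{eq:large}
|G_k|\geq C^{-1}e^{k(c_1-c_0)/2}\quad\text{on }\Omega_0 .
\end{equation}

\subsection{Step 4}\label{sec:step4}
By Lemma~\ref{l:changeJ}, we may assume that $X_k$ is the zero set of a transverse, asymptotically $J$-holomorphic section $s_k$. We deform it in three stages, all supported in $\Omega_4$.

\textit{Stage 1: making the section holomorphic near $W$.} Let $u_k$ be given by Lemma~\ref{l:dbar} for $\Omega=\Omega_5$. Then $\sup\|\chi u_k\|\to0$. By Remark~\ref{r:stable}, the zero sets of $s_k-\tau\chi u_k$, $\tau\in[0,1]$, form a nearly complex isotopy. The section
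\[
s_k'=s_k-\chi u_k
\]
is bounded, transverse on $M$, and holomorphic on $\Omega_3$.

\textit{Stage 2: adding $t_k$.} Consider the pencil
\[
\sigma_z=s_k'+z\,t_k,\qquad z\in\C,\quad|z|<2 .
\]
By \eqref{eq:small} and Remark~\ref{r:stable}, the zero set of $\sigma_z$ is smooth and nearly complex on $M\setminus\Omega_2$, uniformly in $z$. On $\Omega_3$ we have no uniform estimate. However, $\sigma_z$ is holomorphic there, so its zero set is a complex hypersurface wherever $\sigma_z$ vanishes transversally. It remains to avoid the singular members of the pencil.

Fix a large $k\in I$, and let
\[
\Sigma=\{(z,x)\;:\;|z|<2,\ x\in\Omega_3,\ \sigma_z(x)=0,\ \nabla\sigma_z(x)=0\}.
\]
This is a closed analytic subset of $\{|z|<2\}\times\Omega_3$. By the preceding paragraph it lies in $\{|z|<2\}\times\overline\Omega_2$, so it is proper over the disk. By Remmert's theorem its image is an analytic subset of the disk. The image misses $0$, because $s'_k$ is transverse. Hence it is discrete.

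Choose a path in the complement of this discrete set from $0$ to a point $z_k$ with $1\leq|z_k|<2$. The zero sets of $\sigma_z$ along the path form a nearly complex isotopy.

\textit{Stage 3: passing exactly through $W$.} On $\Omega_0$ we have
\[
\sigma_{z_k}=z_kG_k\,(w+e_k),\qquad e_k=(z_kG_k)^{-1}s_k' .
\]
Here $e_k$ is a holomorphic section of the fixed bundle $\nu$. By \eqref{eq:large} it tends to zero uniformly. By the Cauchy estimates it also tends to zero in $C^1$ on compact subsets of $\Omega_0$.

Let $\chi_0$ be a cutoff function equal to $1$ near $W$ and supported in $\Omega_0$. On $\Omega_0$, replace $\sigma_{z_k}$ by
\[
z_kG_k\bigl(w+(1-\tau\chi_0)e_k\bigr),\qquad\tau\in[0,1].
\]
On the support of $\chi_0$, the section in parentheses converges to $w$ in $C^1$, uniformly in $\tau$. So its zero set is smooth and nearly complex there. Elsewhere nothing changes. At $\tau=1$, the zero set $Y_k$ coincides near $W$ with $\{w=0\}=\operatorname{int}V$, and therefore contains $W$. This proves Theorem~\ref{thm:ext}.\qed

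\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $e$ be the exponent of the torsion subgroup of $H^2(W;\Z)$. If $f$ is a formal embedding of degree $k$, then $f^*L^e$ is trivial. So $f$ is a formal embedding of every degree congruent to $k$ modulo $e$.

For each residue class which admits a formal embedding, choose one and realize it by Proposition~\ref{p:realize}. For all large $k$ in that class, Theorem~\ref{thm:ext} places $W$ in a hypersurface $Y_k$ symplectomorphic to $X_k$. There are finitely many classes, so a single $k_0$ serves for all of them. The converse was noted after Definition~\ref{d:formal}.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Rational homology balls in surfaces of general type}
Over a $2$-complex, a complex vector bundle is determined by its rank and first Chern class. So for $m=2$, the second condition of Definition~\ref{d:formal} reads
\begin{equation}\label{eq:dim4}
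c_1(W)=-f^*\bigl(K_M+k\,c_1(L)\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
Homotopy classes of maps $B_{p,q}\to\C P^3$ correspond to classes $h\in H^2(B_{p,q};\Z)\cong\Z/p$, and all of these are torsion. Equation~\eqref{eq:dim4} becomes $c_1(B_{p,q})=(4-k)h$. By \eqref{eq:c1}, it has a solution exactly when $k-4$ is a unit modulo $p$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canonical}]
If $W$ embeds, then $c_1(W)=-K_X|_W$ is divisible by $r$. It is torsion because the symplectic form is exact on $W$.

For the converse, let $A$ be the torsion subgroup of $H^2(W;\Z)$, and suppose that $c_1(W)=rh$ with $h\in A$. The group $H^2(M;\Z)$ is free. By the Lefschetz theorem, it injects into $H^2(X;\Z)$ with torsion-free cokernel. So $K_M+k\,c_1(L)=r\xi$ with $\xi$ primitive. Choose a homomorphism $\theta:H^2(M;\Z)\to A$ with $\theta(\xi)=-h$.

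The natural map $M\to K(\Z^{b_2(M)},2)$ is $2$-connected, and $W$ has the homotopy type of a $2$-complex. So $\theta=f^*$ for some map $f:W\to M$. By \eqref{eq:dim4}, $f$ is a formal embedding of degree $k$. There are finitely many possible $\theta$, so it suffices to find a threshold $k_0$ for each fixed one.

Fix a K\"ahler form $\omega\in c_1(L)$. Proposition~\ref{p:realize} and Theorem~\ref{thm:ext} give $W\subset Y_k\sim X$ for the large degrees $k$ belonging to $\theta$. Let $\kappa$ be a closed real $(1,1)$-form representing $K_M$. Since $\theta(K_M)$ is torsion, $\kappa$ is cohomologous to a form $\kappa'$ which vanishes near $W$. As noted after Definition~\ref{d:sim}, Moser's theorem gives, for large $k$,
\[
(X,\omega+\kappa/k)\cong(Y_k,\omega+\kappa/k)\cong(Y_k,\omega+\kappa'/k)\supset(W,d\lambda).
\]
Now $k\omega+\kappa$ is a K\"ahler form on $X$ in the class $K_X$, and all such forms are isotopic. The Liouville flow embeds $(W,d\lambda)$ in $(W,k\,d\lambda)$. This gives the required embedding. The last assertion of the theorem follows from \eqref{eq:c1}.
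\end{proof}

Since $W$ may be disconnected, any finite collection of balls $B_{p_i,q_i}$ embeds \textit{disjointly} in these surfaces for large $k$, provided each $p_i$ is prime to $r$.

\subsection{Lagrangian submanifolds of projective hypersurfaces}

\begin{cor}\label{cor:lag}
Let $Q$ be a closed $m$-manifold. For all large $k$, it admits a Lagrangian embedding in a smooth hypersurface of degree $k$ in $\C P^{m+1}$ if and only if there is a complex line bundle $\eta$ on $Q$, with $c_1(\eta)$ torsion, such that
\[
(TQ\otimes\C)\oplus\eta^{\otimes k}\oplus\underline\C\;\cong\;\eta^{\oplus(m+2)} .
\]
This holds for all $k$ if $Q$ is stably parallelizable. In particular it holds for every orientable $3$-manifold and every homotopy sphere.
\end{cor}

\begin{proof}
Let $W\subset T^*Q$ be a disk bundle, with a Weinstein structure. Then $TW|_Q=TQ\otimes\C$. Homotopy classes of maps $f:Q\to\C P^{m+1}$ correspond to line bundles $\eta=f^*\mathcal O(1)$, and
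\[
f^*T\C P^{m+1}\oplus\underline\C\cong\eta^{\oplus(m+2)}.
\]
Stably isomorphic complex bundles of rank $m+1$ over $Q$ are isomorphic. So the stated condition is the existence of a formal embedding of degree $k$. A Lagrangian embedding of $Q$ gives one, and the converse is Theorem~\ref{thm:main}. For the last assertions, take $\eta$ trivial.
\end{proof}

\subsection{Milnor fibers}
Let $F_k=\{z_0^k+\dots+z_m^k=1\}\subset\C^{m+1}$, with its complete Liouville structure. An embedding is \textit{exact} if it preserves the Liouville forms up to an exact form.

\begin{thm}\label{thm:milnor}
For a Weinstein domain $W$ of dimension $2m$, the following are equivalent:
\begin{itemize}
\item $TW$ is trivial as a complex vector bundle;
\item $W$ embeds symplectically in $F_k$ for some $k$;
\item $W$ has an exact symplectic embedding in $F_k$ for all large $k$.
\end{itemize}
\end{thm}

\begin{proof}
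The bundle $TF_k$ is stably trivial, and a stably trivial complex bundle of rank $m$ over an $m$-complex is trivial. So it is enough to deduce the third statement from the first.

Take $M=\C P^{m+1}$, and let $P$ be the hyperplane at infinity. On $M\setminus P$ we have $\omega=d\Lambda$, where $\Lambda=d^c\log(1+|z|^2)$. A constant map is a formal embedding of every degree. Apply Proposition~\ref{p:realize} in $M\setminus P$ to obtain $g:W\to M\setminus P$. Then apply Lemma~\ref{l:twist} with the closed forms $\beta_t=t(\lambda-g^*\Lambda)$. We obtain a Weinstein hypersurface $W\subset M\setminus P$, with trivial normal bundle, on which $\Lambda-\lambda$ is exact.

Let $X_k$ be holomorphic Donaldson hypersurfaces. After an arbitrarily small holomorphic perturbation, they meet $P$ transversally. Theorem~\ref{thm:ext} gives $Y_k\supset W$ and an isotopy from $Y_k$ to $X_k$ which is stationary near $P$. Along this isotopy, the restrictions of $\Lambda$ vary by compactly supported $1$-forms. Moser's argument therefore gives an exact symplectomorphism $Y_k\setminus P\to X_k\setminus P$.

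Thus $W$ embeds exactly in the affine hypersurface $X_k\setminus P$, and hence in a large Liouville domain of it. The smooth hypersurfaces of degree $k$ transverse to $P$ form a connected family containing the closure of $F_k$. So the completion of this domain is exact symplectomorphic to $F_k$ (see \cite[\S4b]{Se}).
\end{proof}

\subsection{Other rational homology balls in a fixed surface}
By \eqref{eq:c1}, Theorem~\ref{thm:ES} bounds the order of $c_1$ on the balls $B_{p,q}$ embedded in a given surface. We end by noting that no such bound holds for general Weinstein rational homology balls. The growth of $k_0$ in Theorem~\ref{thm:balls} is therefore not forced by the order of $c_1$ alone.

\begin{prop}
Let $X$ be a smooth projective surface with $K_X$ ample and $b_1(X)=0$, equipped with a K\"ahler form in the class $K_X$. For every large $n$, the surface $X$ contains a Weinstein rational homology ball $B$ such that $c_1(B)$ has order $n$.
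\end{prop}

\begin{proof}
Let $D\in|nK_X|$ be smooth. Then $X\setminus D$ retracts onto a Stein domain $U$, whose symplectic form is the given one. The kernel of $H^2(X;\Z)\to H^2(U;\Z)$ is generated by $[D]=nK_X$, so $c_1(U)$ has order $n$. The exact sequence
\[
H_2(X)\xrightarrow{\ \cdot D\ }\Z\to H_1(U)\to H_1(X)\to0
\]
shows that $H_1(U)$ is finite.

Up to Weinstein homotopy, $U$ is obtained from a connected $1$-handlebody $U'$ by attaching $2$-handles along a Legendrian link \cite{CE}. Choose a sublink whose classes form a basis of $H_1(U';\Q)$, and attach only the corresponding handles. The result is a Weinstein rational homology ball $B$. After rescaling, it embeds in $U$ by Theorem~\ref{thm:CE}.

The map $H_1(B)\to H_1(U)$ is a surjection of finite groups. Dually, the torsion subgroup of $H^2(U;\Z)$ injects into $H^2(B;\Z)$. Hence $c_1(B)$ has order $n$.
\end{proof}

\end{document}
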